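\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mhm}{\mathrm{MHM}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{A convexity theorem for the syzygies of Hodge filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be an irreducible Harish-Chandra module with real infinitesimal character $\lambda$. By a theorem of Davis and Vilonen, the associated graded of its Hodge filtration decides whether $V$ is unitary. We show that every $K$-type in the minimal free resolution of this graded module lies in an explicit polytope built from the convex hull of $W\lambda$. This follows from a bound on the weights of an arbitrary equivariant mixed Hodge module at the fixed points of a $\mb{C}^\times$-action. We deduce that the Hodge filtration of every tempered representation is generated by its lowest piece, settling a question left open by Davis and Vilonen. We also obtain a bottom layer generation theorem for cohomological induction, finite projective resolutions of Harish-Chandra modules by $K$-types from the polytope, and a numerical sufficient condition for unitarity.
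\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Following a proposal of Schmid and Vilonen \cite{SV}, Davis and Vilonen \cite{DV} proved that the unitarity of an irreducible Harish-Chandra module $V$ with real infinitesimal character is determined by the associated graded $\Gr^F V$ of its Hodge filtration. This turns a question about Hermitian forms into a question about a graded module over a polynomial ring. The character of that module can be computed by wall crossing, but the module itself has been described only in special cases, such as tempered \cite{DV} and unipotent \cite{DMB} representations. Even for tempered $V$, its generators were not determined in general. In this paper we bound the generators, relations and higher syzygies of $\Gr^F V$ for every $V$.

The model for our result is a classical principle: the homology of a representation remembers its infinitesimal character. The Casselman--Osborne theorem \cite{CO} places the weights of $\mf{n}$-homology on a shifted Weyl group orbit, and the theorem of Huang and Pand\v{z}i\'c \cite{HP} does the same for Dirac cohomology. Both rest on the action of the center of the enveloping algebra. That action is lost on passing to an associated graded, and for an arbitrary good filtration there is no bound at all. We show that for the Hodge filtration the principle survives, with the Weyl group orbit replaced by its convex hull.

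The underlying statement holds on any smooth variety. Let $\mb{C}^\times$ act on a smooth quasi-projective variety $X$ and let $Z$ be a component of the fixed locus. Write $n^+$ (resp., $n^-$) for the sum of the absolute values of the positive (resp., negative) weights on its normal bundle. A twisting parameter $\lambda$ for Hodge modules is an equivariant $\mb{R}$-line bundle, so it has a weight $\lambda_Z \in \mb{R}$ along $Z$. We view $Z$ inside the zero section of $T^*X$.

\begin{thm} \label{thm:intro local}
Let $\mc{M}$ be a $\mb{C}^\times$-equivariant $\lambda$-twisted mixed Hodge module on $X$. Then every weight of the derived restriction of $\Gr^F\mc{M}$ to $Z \subset T^*X$ lies in the interval $[\lambda_Z - n^-, \lambda_Z + n^+]$.
\end{thm}

This is a grade restriction rule in the sense of \cite{HL}, of the type that defines stable envelopes \cite{Ok}. In equivariant $K$-theory, such bounds are known for motivic Chern classes and their twisted versions \cite{FRW, KW}. Theorem \ref{thm:intro local} bounds each cohomology sheaf and not only their alternating sum, which is what our applications require.

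The proof uses the semi-continuity theorem of \cite{DV}, and it borrows the induction on supports from the proof of Kodaira vanishing given there. The new step is to deform along \emph{two} equations for the same divisor, having different weights. Going up along one and down along the other returns us to the original Hodge module with all weights shifted. A weight above the bound would be untouched by the walls crossed on the way, so it would force a still larger weight to occur.

Next, let $G$ be a connected complex reductive group with Lie algebra $\mf{g}$, abstract Cartan subalgebra $\mf{h}$, Weyl group $W$ and flag variety $\mc{B}$. If $x$ is a cocharacter of $G$ with dominant representative $x^+ \in \mf{h}$, and $E$ is a finite dimensional space on which $x$ acts with weights $a_i$, put
\begin{equation} \label{eq:support functions}
m_\lambda(x) = \max_{w \in W}\langle w\lambda, x^+\rangle \quad (\lambda \in \mf{h}^*_\mb{R}), \qquad \rho_E(x) = \frac14\sum_i |a_i|.
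\end{equation}
Thus $m_\lambda$ is the support function of $\conv(W\lambda)$, and $\rho_\mf{g} = m_\rho$.

\begin{thm} \label{thm:intro flag}
Let $\lambda \in \mf{h}^*_\mb{R}$ be dominant and let $\mc{M} \in \mhm(\mc{D}_\lambda)$ be equivariant under a cocharacter $x$ of $G$. Then the weights of $x$ on $\Tor^{S(\mf{g})}_\bullet(\Gr^F\Gamma(\mc{M}), \mb{C})$ are at most $m_\lambda(x) + \rho_\mf{g}(x)$.
\end{thm}

Now fix a real reductive group, possibly non-linear, with Harish-Chandra pair $(\mf{g}, K)$ and Cartan decomposition $\mf{g} = \mf{k} \oplus \mf{s}$. Choose a Cartan subalgebra $\mf{t} \subset \mf{k}$ and a positive system for $\mf{k}$, with half sum $\rho_c$. Consider the polytope
\[ \Pi_\lambda = \conv(W\lambda)|_\mf{t} + \Big\{\sum_\beta c_\beta \beta \;\Big|\; 0 \leq c_\beta \leq \tfrac12\Big\} \subset \mf{t}^*_\mb{R},\]
where $\beta$ runs over the weights of $\mf{s}$, with multiplicity. We call a $K$-type \emph{$\lambda$-small} if its highest weights $\mu$ satisfy $\mu + \rho_c \in \Pi_\lambda$. Only finitely many $K$-types are $\lambda$-small. Our main result for real groups is the following.

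\begin{thm} \label{thm:intro hc}
Let $V$ be an irreducible Harish-Chandra module with real infinitesimal character $\lambda$. Then for every $i$, all $K$-types in $\Tor_i^{S(\mf{s})}(\Gr^F V, \mb{C})$ are $\lambda$-small. In particular, the Hodge filtration of $V$ is generated by its $\lambda$-small $K$-types.
\end{thm}

The bound is attained: for a discrete series representation, the lowest $K$-type gives a vertex of $\Pi_\lambda$. For semisimple $G$, the $\rho$-small $K$-types are the unitarily small $K$-types of Salamanca-Riba and Vogan \cite{SRV}. The polytope $\Pi_0$ is the one that appears in the work of \v{S}penko and Van den Bergh \cite{SVdB} and of Halpern-Leistner and Sam \cite{HLS} on quasi-symmetric representations. For the Euler characteristic of $\Tor$, a bound of this kind can be obtained from the deformation to tempered representations in \cite{ALTV}. An Euler characteristic does not detect generators, however, since they may cancel against relations.

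A first consequence does not mention Hodge theory. It plays the role for real groups that the resolutions of Schneider and Stuhler \cite{ScSt} play for $p$-adic groups.

\begin{cor} \label{cor:intro resolution}
Let $V$ be a Harish-Chandra module with real generalized infinitesimal character $\lambda$. Then $V$ has a resolution of length at most $\dim \mf{s}$ by modules $U(\mf{g}) \otimes_{U(\mf{k})} E_i$, where each $E_i$ is a finite sum of $\lambda$-small $K$-types. For irreducible $V$, it can be chosen to be a strict resolution of $(V, F_\bullet)$.
\end{cor}

For complex groups, Theorem \ref{thm:intro hc} also bounds the syzygies of normalized nilpotent orbit closures (Corollary \ref{cor:orbits}).

Theorem \ref{thm:intro hc} is most effective when it is played against a lower bound on $K$-types. Cohomological induction supplies one.

\begin{thm} \label{thm:intro bottom}
Suppose that $V$ is cohomologically induced in the weakly good range from an irreducible module with real infinitesimal character. Then $\Gr^F V$ is generated by its bottom layer.
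\end{thm}

A sharper form is Theorem \ref{thm:bottom}. For related uses of the Hodge filtration in the case of closed orbits, see \cite{MO}. From the sharper form we obtain:

\begin{thm} \label{thm:intro tempered}
Let $V$ be an irreducible tempered Harish-Chandra module with real infinitesimal character, and let $F_cV$ be the lowest non-zero piece of its Hodge filtration. Then $F_{c + p}V = F_pU(\mf{g}) \cdot F_cV$ for all $p \geq 0$.
\end{thm}

Davis and Vilonen prove the corresponding statement for sheaves on $\mc{B}$. They prove the global statement for certain principal series of split groups, and leave the general case open \cite[remarks after Theorem 9.2]{DV}. For complex groups, Theorem \ref{thm:intro tempered} amounts to Broer's generation theorem for dominant line bundles on $T^*\mc{B}$ \cite{Br}.

Finally, we turn to unitarity. Identify $\mf{s}^*$ with $\mf{s}$. We say that a nilpotent element $e \in \mf{s}$ is \emph{excluded by $\lambda$} if there is a cocharacter $y$ of $K$, centralizing a normal $\mf{sl}_2$-triple $(e, h, f)$, such that
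\begin{equation} \label{eq:excluded}
m_\lambda(y) + m_\lambda(-y) < 2\rho_{\mf{g}^e}(y).
\end{equation}
Here $\mf{g}^e$ is the centralizer of $e$. The condition depends only on $\lambda$ and the orbit of $e$.

\begin{thm} \label{thm:intro unitarity}
Let $V$ be an irreducible Harish-Chandra module with real infinitesimal character $\lambda$.
\begin{enumerate}
\item If $e$ is excluded by $\lambda$, then the closure of the orbit $K^0e$ of the identity component of $K$ is neither a component nor an embedded component of the support of $\Gr^F V$.
\item Suppose that $V$ is Hermitian and that its associated cycle is the closure of one $K$-orbit $\mb{O}$, with multiplicity one. If every point of $\overline{\mb{O}} - \mb{O}$ is excluded by $\lambda$, then $V$ is unitary.
\end{enumerate}
\end{thm}

The idea of proving unitarity by ruling out embedded components is due to Davis and Mason-Brown \cite{DMB}. They do so under hypotheses on the annihilator of $V$, where we use a linear inequality on $\lambda$. The inequality recovers, for instance, the full range of Stein's complementary series (\S\ref{subsec:stein}).

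These results fall short of a description of the unitary dual. They bound the syzygies of $\Gr^F V$ without computing them, and we do not address the sign conjecture of \cite{SV}. The condition in Theorem \ref{thm:intro unitarity}(2) is sufficient but not necessary, and it cannot hold if the centralizer in $K$ of some boundary point contains no non-central torus.

\subsection{Conventions}

Varieties are quasi-projective over $\mb{C}$, and mixed Hodge modules have complex coefficients. We use the notation and numbering of \cite{DV}. In particular, the roots of a Borel subgroup are negative, so that $\mc{O}(\mu)$ is semi-ample on $\mc{B}$ for dominant $\mu$. We write $S(E)$ for the symmetric algebra of $E$, and $\mb{C}_k$ for the character of $\mb{C}^\times$ of weight $k$. We identify a cocharacter with its derivative, and we suppress shifts in the grading of $\Gr^F$.

\subsection{Outline of the paper}

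In \S\ref{sec:background} we collect the results of \cite{DV} used throughout. The general theory is in \S\ref{sec:weights}, where we reduce weight bounds to the fixed locus and prove Theorem \ref{thm:intro local}. In \S\ref{sec:flag} we apply this reduction to the flag variety. The remaining sections concern real groups: \S\ref{sec:hc} contains Theorem \ref{thm:intro hc} and its first consequences, \S\ref{sec:induction} treats cohomological induction and tempered representations, and \S\ref{sec:unitarity} treats unitarity.

\section{Twisted Hodge modules} \label{sec:background}

This section fixes notation and states the results that we take from the literature.

\subsection{The equivariant categories} \label{subsec:categories}

Let $X$ be a smooth connected variety and $\tilde X \to X$ a torsor under a torus $H$. Each $\mu \in \mb{X}^*(H)$ defines a line bundle $\mc{O}(\mu)$ on $X$. Let an algebraic group $K$ act on $\tilde X$, commuting with $H$. For $\lambda \in \mf{h}^*_\mb{R} = \mb{X}^*(H) \otimes \mb{R}$, we have the abelian category $\mhm^K_\lambda(\tilde X)$ of $K$-equivariant $\lambda$-twisted mixed Hodge modules \cite[\S\S2.2--2.3]{DV}. We regard its objects as filtered modules over a sheaf of twisted differential operators on $X$. For $\lambda = \mu \in \mb{X}^*(H)$, this is the sheaf of differential operators on $\mc{O}(\mu)$. Equivariance is always strong: the derivative of the $K$-action is the action of $\Lie(K)$ by differential operators. We use three standard properties.

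\begin{enumerate}
\item[(H1)] The functor $\Gr^F$ is exact, with values in $K$-equivariant coherent sheaves on $T^*X$. Tensoring with $\mc{O}(\mu)$ changes the twist from $\lambda$ to $\lambda + \mu$ and commutes with $\Gr^F$.
\item[(H2)] Let $i \colon Z \to X$ be a smooth $K$-stable closed subvariety with normal bundle $N$. An object supported on $Z$ has the form $i_*\mc{M}'$, and by \cite[Proposition 4.1]{DV},
\[ \Gr^F i_*\mc{M}' \cong S(\mc{T}_X|_Z) \otimes_{S(\mc{T}_Z)} \Gr^F\mc{M}' \otimes \det N.\]
\item[(H3)] Let $f \neq 0$ be a $K$-invariant section of $\mc{O}(\nu)$ and let $j \colon U \to X$ be the inclusion of $\{f \neq 0\}$. For $\mc{N} \in \mhm^K_\lambda(\tilde U)$ and $s \in \mb{R}$, tensoring with the rank one unitary local system $f^s$ gives $f^s\mc{N} \in \mhm^K_{\lambda + s\nu}(\tilde U)$. If $s \in \mb{Z}$, then $f^s\mc{N} \cong \mc{N} \otimes \mc{O}(s\nu)$. The extension functors $j_!$ and $j_*$ are exact, preserve the twist, and commute with tensoring by $\mc{O}(\mu)$.
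\end{enumerate}

\begin{thm}[{\cite[Theorem 3.4 and \S3.5]{DV}}] \label{thm:semicontinuity}
In the situation of \textup{(H3)}, for each $s \in \mb{R}$ and all sufficiently small $\epsilon > 0$ there are $K$-equivariant isomorphisms of coherent sheaves on $T^*X$
\[ \Gr^F j_!f^{s - \epsilon}\mc{N} \cong \Gr^F j_!f^s\mc{N}, \qquad \Gr^F j_*f^{s + \epsilon}\mc{N} \cong \Gr^F j_*f^s\mc{N}.\]
\end{thm}

\subsection{Flag varieties and real groups}

For $X = \mc{B}$ we take $\tilde X = \tilde{\mc{B}}$ to be the base affine space, and we write $\mhm(\mc{D}_\lambda, K) = \mhm^K_{\lambda - \rho}(\tilde{\mc{B}})$. The global sections of such an object have infinitesimal character $\lambda$, and they are filtered by $F_p\Gamma(\mc{M}) = \Gamma(F_p\mc{M})$.

\begin{thm}[{\cite[Theorem 1.3]{DV}}] \label{thm:vanishing}
If $\lambda \in \mf{h}^*_\mb{R}$ is dominant and $\mc{M} \in \mhm(\mc{D}_\lambda)$, then the sheaves $F_p\mc{M}$ have no higher cohomology. Hence $\mathrm{R}\Gamma(T^*\mc{B}, \Gr^F\mc{M}) = \Gr^F\Gamma(\mc{M})$.
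\end{thm}

A real reductive group is a finite cover of an open subgroup of a real form of $G$. We write $\theta$ for its Cartan involution and $K$ for the complexification of its maximal compact subgroup. An irreducible Harish-Chandra module $V$ with real infinitesimal character is $\Gamma(\mc{M})$ for an irreducible $\mc{M} \in \mhm(\mc{D}_\lambda, K)$ with $\lambda$ dominant. This defines the Hodge filtration of $V$ up to a shift \cite[\S8.1]{DV}. If $V$ is Hermitian, then it carries a $K$-equivariant involution $\theta$, compatible with $\theta$ on $\mf{g}$ and unique up to sign.

\begin{thm}[{\cite[Theorem 1.8]{DV}}] \label{thm:criterion}
For Hermitian $V$ as above, $\theta$ preserves $F_\bullet V$. The module $V$ is unitary if and only if one of $\pm\theta$ acts by $(-1)^p$ on $\Gr^F_pV$ for all $p$.
\end{thm}

\section{Weights of equivariant Hodge modules} \label{sec:weights}

Throughout this section, $K = A := \mb{C}^\times$. In \S\ref{subsec:reduction} we show that an upper bound on weights holds for all Hodge modules once it holds for those supported on the fixed locus $X^A$. In \S\ref{subsec:fixed} we describe the latter modules and deduce Theorem \ref{thm:intro local}.

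\subsection{Reduction to the fixed locus} \label{subsec:reduction}

We will measure weights in two different ways, so we isolate the properties that the argument needs.

\begin{defn}
A \emph{weight function} assigns to each isomorphism class of $A$-equivariant coherent sheaves $\mc{E}$ on $T^*X$ a finite set $\wt(\mc{E}) \subset \mb{Z}$, subject to two conditions.
\begin{enumerate}
\item[(W1)] For a short exact sequence, each of the three sets is contained in the union of the other two.
\item[(W2)] $\wt(\mc{E} \otimes \mb{C}_k) = \wt(\mc{E}) + k$.
\end{enumerate}
For a Hodge module we abbreviate $\wt(\mc{M}) = \wt(\Gr^F\mc{M})$.
\end{defn}

We assume that there are $\chi, \mu \in \mb{X}^*(H)$ such that
\begin{equation} \label{eq:enough}
\begin{gathered}
\mc{O}(\chi) \cong \mc{O}_X \otimes \mb{C}_1 \text{ equivariantly, and}\\
\text{a finite dimensional $A$-stable space of sections of $\mc{O}(\mu)$ embeds $X$.}
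\end{gathered}
\end{equation}
This can always be arranged by enlarging $H$. Indeed, $X$ embeds equivariantly in a projective space \cite{Su}, and we may replace $\tilde X$ by its fiber product with the $\mb{C}^\times$-torsors of $\mc{O}(1)$ and $\mc{O}_X \otimes \mb{C}_1$. The original Hodge modules are then the ones with twist zero along the new factors.

\begin{thm} \label{thm:reduction}
Assume \eqref{eq:enough}, and let $\wt$ be a weight function. Let $b \colon \mf{h}^*_\mb{R} \to \mb{R}$ be a continuous function with $b(\lambda + c\chi) = b(\lambda) + c$ for all $c \in \mb{R}$. Suppose that
\begin{equation} \label{eq:bound}
\wt(\mc{M}) \subset (-\infty, b(\lambda)]
\end{equation}
for all $\lambda$ and all $\mc{M} \in \mhm^A_\lambda(\tilde X)$ supported on $X^A$. Then \eqref{eq:bound} holds for all $\lambda$ and all $\mc{M} \in \mhm^A_\lambda(\tilde X)$.
\end{thm}

\begin{proof}
We show by noetherian induction on a closed $A$-stable subset $Y \subset X$ that \eqref{eq:bound} holds for all objects supported in $Y$, of every twist. We may assume that some irreducible component $Y_1$ of $Y$ is not contained in $X^A$.

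If the sections in \eqref{eq:enough} had only one weight after restriction to $Y_1$, then $A$ would act trivially on $Y_1$. So there are sections $g_1, g_2$ of $\mc{O}(\mu)$, of weights $a_1 > a_2$, neither of which vanishes identically on $Y_1$. Let $j \colon U \to X$ be the inclusion of $\{g_1g_2 \neq 0\}$. Then $Y - U$ is a proper closed $A$-stable subset of $Y$, so \eqref{eq:bound} holds for objects supported there. Put
\[ f_1 = g_1^2g_2, \qquad f_2 = g_1g_2^2, \qquad a = a_1 - a_2 > 0.\]
Each $f_i$ is non-zero exactly on $U$. It is an \emph{invariant} section of $\mc{O}(\nu_i)$, where
\[ \nu_1 = 3\mu - (2a_1 + a_2)\chi, \qquad \nu_2 = 3\mu - (a_1 + 2a_2)\chi.\]
Note that $\nu_1 - \nu_2 = -a\chi$.

Let $\mc{M} \in \mhm^A_\lambda(\tilde X)$ be supported in $Y$. The kernel and cokernel of $j_!j^*\mc{M} \to \mc{M}$ are supported in $Y - U$. By (H1) and (W1), it is therefore enough to prove \eqref{eq:bound} for $j_!j^*\mc{M}$. Suppose that it fails, and let
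\[ n = \max \wt(j_!j^*\mc{M}) > b(\lambda).\]
For $(s, t) \in \mb{R}^2$ consider
\[ \mc{N}_{s, t} = f_1^sf_2^tj^*\mc{M}, \quad \text{of twist} \quad \lambda_{s, t} = \lambda + s\nu_1 + t\nu_2,\]
and the open set $\Omega = \{(s, t) \mid b(\lambda_{s, t}) < n\}$.

The kernel and cokernel of $j_!\mc{N}_{s, t} \to j_*\mc{N}_{s, t}$ are supported in $Y - U$. For $(s, t) \in \Omega$, the induction hypothesis shows that $n$ is not a weight of either. Hence, by (W1),
\begin{equation} \label{eq:property}
n \in \wt(j_!\mc{N}_{s, t}) \iff n \in \wt(j_*\mc{N}_{s, t}) \qquad \text{for $(s, t) \in \Omega$}.
\end{equation}
Now apply Theorem \ref{thm:semicontinuity} to $f_1$. The truth of the left side of \eqref{eq:property} is unchanged when $s$ decreases slightly, and the truth of the right side is unchanged when $s$ increases slightly. So their common truth value is locally constant along horizontal lines in $\Omega$. Using $f_2$, it is also locally constant along vertical lines. It is therefore constant on each connected component of $\Omega$.

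For $0 \leq u \leq 1$ we have $b(\lambda_{u, -u}) = b(\lambda) - ua < n$. So $(0, 0)$ and $(1, -1)$ lie in the same component of $\Omega$, and hence $n \in \wt(j_!\mc{N}_{1, -1})$. On the other hand, (H3) gives
\[ j_!\mc{N}_{1, -1} \cong j_!j^*\mc{M} \otimes \mc{O}(-a\chi),\]
whose associated graded is $\Gr^Fj_!j^*\mc{M} \otimes \mb{C}_{-a}$. By (W2), we conclude that $n + a \in \wt(j_!j^*\mc{M})$. This contradicts the maximality of $n$.
\end{proof}

\subsection{Modules on the fixed locus} \label{subsec:fixed}

Let $Z$ be a component of $X^A$. It is smooth, and $\mc{T}_X|_Z = \mc{T}_Z \oplus N$, where $N$ is the sum of the non-zero weight spaces. Let $\lambda \mapsto \lambda_Z$ be the linear form on $\mf{h}^*_\mb{R}$ that sends a character $\nu$ to the weight of $A$ on the fibers of $\mc{O}(\nu)|_Z$.

\begin{lem} \label{lem:fixed}
If $\mc{M} = i_*\mc{M}' \in \mhm^A_\lambda(\tilde X)$ is supported on $Z$, then
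\[ \Gr^F\mc{M} \cong \Gr^F\mc{M}' \otimes_{\mc{O}_Z} S(N) \otimes \det N,\]
and $A$ acts on the sheaf $\Gr^F\mc{M}'$ on $Z$ with the single weight $\lambda_Z$.
\end{lem}

\begin{proof}
The isomorphism is (H2). Since $A$ acts trivially on $Z$, its generating vector field on $\tilde X|_Z$ comes from an element of $\mf{h}$. Its image among the $\lambda$-twisted differential operators on $Z$ is thus a constant, depending linearly on $\lambda$. Testing on the modules $\mc{O}(\nu)|_Z$ shows that the constant is $\lambda_Z$. The claim now follows from strong equivariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro local}]
Enlarge $H$ so that \eqref{eq:enough} holds. Let $\wt(\mc{E})$ be the set of weights on the cohomology sheaves of the derived restriction of $\mc{E}$ to $Z \subset T^*X$. This is a weight function, and we take $b(\lambda) = \lambda_Z + n^+$.

Objects supported on the other components of $X^A$ have no weights. For $\mc{M}$ supported on $Z$, restrict first to $T^*X|_Z$. The resulting cohomology sheaves are $\Gr^F\mc{M} \otimes \wedge^kN^*$. By Lemma \ref{lem:fixed} they are free over $S(N)$, so restricting further to $Z$ leaves only weights of the form $\lambda_Z$ plus a weight of $\det N \otimes \wedge^kN^*$. Such a weight is $\lambda_Z$ plus the sum of some of the weights of $N$, so it is at most $b(\lambda)$. Theorem \ref{thm:reduction} now gives the upper bound for all $\mc{M}$. The lower bound follows by inverting the action.
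\end{proof}

\section{Syzygies on the flag variety} \label{sec:flag}

We now apply Theorem \ref{thm:reduction} to a weight function defined by global sections. The deformations in its proof need not preserve dominance, so we work with all real twists at once.

\begin{thm} \label{thm:flag}
Let $A$ act on $\tilde{\mc{B}}$ through a cocharacter $x$ of $G$. For any $\lambda \in \mf{h}^*_\mb{R}$ and $\mc{M} \in \mhm(\mc{D}_\lambda, A)$, the weights of $A$ on the cohomology of
\[ \mathrm{R}\Gamma(T^*\mc{B}, \Gr^F\mc{M}) \otimes^{\mathrm{L}}_{S(\mf{g})} \mb{C} \]
are at most $m_\lambda(x) + \rho_\mf{g}(x)$.
\end{thm}

\begin{proof}
Let $\wt(\mc{E})$ be the set of weights on the cohomology of $\mathrm{R}\Gamma(\mc{E}) \otimes^{\mathrm{L}}_{S(\mf{g})} \mb{C}$. This cohomology is finite dimensional because the moment map $T^*\mc{B} \to \mf{g}^*$ is proper, so $\wt$ is a weight function. The bundle $\mc{O}(2\rho)$ is very ample, so to obtain \eqref{eq:enough} we need only adjoin $\chi$. On a twist $\lambda - \rho + c\chi$, let $b$ take the value $m_\lambda(x) + \rho_\mf{g}(x) + c$. By Theorem \ref{thm:reduction}, it suffices to check \eqref{eq:bound} for $\mc{M} = i_*\mc{M}'$ supported on a component $Z$ of $\mc{B}^A$.

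The cocharacter $x$ lies in the Borel subgroup fixing any point of $Z$, and so it determines an element $x_Z \in Wx^+ \subset \mf{h}$. The weight of $\mc{O}(\nu)|_Z$ is $\nu(x_Z)$. Write $\mf{g} = \mf{l} \oplus \mf{l}'$, where $\mf{l}$ is the zero weight space of $x$ and $\mf{l}'$ is the sum of the other weight spaces. The action map splits into $\mf{l} \otimes \mc{O}_Z \to \mc{T}_Z$ and a surjection $\mf{l}' \otimes \mc{O}_Z \to N$, whose kernel we call $N'$. The weights of $N$ are the non-zero numbers $\alpha(x_Z)$, for $\alpha$ a positive root. The weights of $N'$ are their negatives.

By Lemma \ref{lem:fixed}, the complex in question is the hypercohomology on $Z$ of the Koszul complex
\[ \Gr^F\mc{M} \otimes \wedge^\bullet\mf{g} = (\Gr^F\mc{M}' \otimes \wedge^\bullet\mf{l}) \otimes_{\mc{O}_Z} (S(N) \otimes \wedge^\bullet\mf{l}') \otimes \det N.\]
The first factor has the single weight $(\lambda - \rho)(x_Z) + c$. The second is a complex of locally free sheaves with homology sheaves $\wedge^kN'$. The third has weight $2\rho(x_Z)$. Taking cohomology on $Z$ creates no new weights, since $A$ acts trivially on $Z$. So every weight is at most
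\[ (\lambda + \rho)(x_Z) + c + \sum_{\alpha > 0}\max(-\alpha(x_Z), 0) = \lambda(x_Z) + c + \frac12\sum_{\alpha > 0}|\alpha(x_Z)|.\]
The right side is at most $m_\lambda(x) + c + \rho_\mf{g}(x)$, as required.
\end{proof}

Theorem \ref{thm:intro flag} follows from Theorems \ref{thm:flag} and \ref{thm:vanishing}. In the presence of a larger group of symmetries, we can remove the syzygies that are there for trivial reasons.

\begin{cor} \label{cor:subgroup}
Let $K \to G$ be a homomorphism with finite kernel, let $\lambda$ be dominant, and let $V = \Gamma(\mc{M})$ for $\mc{M} \in \mhm(\mc{D}_\lambda, K)$. Let $x$ be a cocharacter of $K$, and let $\kappa(x)$ be the sum of its positive weights on $\mf{k} = \Lie(K)$. Then the weights of $x$ on $\Tor_\bullet^{S(\mf{g}/\mf{k})}(\Gr^FV, \mb{C})$ are at most $m_\lambda(x) + \rho_\mf{g}(x) - \kappa(x)$.
\end{cor}

\begin{proof}
Since $\mf{k}$ preserves the Hodge filtration, $\mf{k} \subset S(\mf{g})$ acts by zero on $\Gr^FV$. Choosing an $x$-stable complement to $\mf{k}$ gives an $x$-equivariant isomorphism
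\[ \Tor_\bullet^{S(\mf{g})}(\Gr^FV, \mb{C}) \cong \Tor_\bullet^{S(\mf{g}/\mf{k})}(\Gr^FV, \mb{C}) \otimes \wedge^\bullet\mf{k}.\]
The weight $\kappa(x)$ occurs in $\wedge^\bullet\mf{k}$, so Theorem \ref{thm:intro flag} gives the result.
\end{proof}

\begin{rmk}
Suppose that $K$ is a Borel subgroup, and let $\rho_K$ be half the sum of its roots. Then $\kappa(x) = \rho_\mf{g}(x) + \rho_K(x)$. The corollary says that each weight $\mu$ of a syzygy of $\Gr^FV$ satisfies $\mu + \rho_K \in \conv(W\lambda)$. For the homology of $V$ itself with respect to the opposite nilradical, the Casselman--Osborne theorem gives $\mu + \rho_K \in W\lambda$.
\end{rmk}

\section{Harish-Chandra modules} \label{sec:hc}

From now on, $(\mf{g}, K)$ is the Harish-Chandra pair of a real reductive group. We identify $\mf{g}/\mf{k}$ with $\mf{s}$.

\subsection{Small $K$-types}

The functions \eqref{eq:support functions} extend from cocharacters to continuous, positively homogeneous functions on $\mf{t}_\mb{R}$. Put
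\[ w_\lambda(x) = m_\lambda(x) + \rho_\mf{s}(x) - \rho_\mf{k}(x).\]

\begin{lem} \label{lem:small}
A $K$-type is $\lambda$-small if and only if each of its weights $\mu$ satisfies $\mu(x) \leq w_\lambda(x)$ for all $x \in \mf{t}_\mb{R}$.
\end{lem}

\begin{proof}
The weights of $\mf{s}$ are stable under negation, so $\Pi_\lambda$ has support function $m_\lambda + \rho_\mf{s}$. Both $\Pi_\lambda$ and $w_\lambda$ are invariant under the Weyl group of $\mf{k}$. Hence both conditions can be tested on highest weights $\mu$ and $\mf{k}$-dominant $x$. For such $x$ we have $\rho_\mf{k}(x) = \rho_c(x)$, and both conditions read $(\mu + \rho_c)(x) \leq m_\lambda(x) + \rho_\mf{s}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro hc}]
As $\mf{k}$ is reductive, $\kappa(x) = 2\rho_\mf{k}(x)$. Since $\rho_\mf{g} = \rho_\mf{k} + \rho_\mf{s}$, Corollary \ref{cor:subgroup} bounds the weights of $\Tor$ by $w_\lambda(x)$ for every cocharacter $x$ of $K$. By homogeneity and continuity the bound holds on all of $\mf{t}_\mb{R}$, and Lemma \ref{lem:small} applies. For the last assertion, a graded $K$-stable complement to $\mf{s} \cdot \Gr^FV$ generates $\Gr^FV$ and is isomorphic to $\Tor_0$.
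\end{proof}

\subsection{Projective resolutions}

For a finite dimensional $K$-module $E$, the $(\mf{g}, K)$-module $P(E) = U(\mf{g}) \otimes_{U(\mf{k})} E$ is projective. A grading on $E$ defines a filtration on $P(E)$ with associated graded $S(\mf{s}) \otimes E$.

\begin{proof}[Proof of Corollary \ref{cor:intro resolution}]
Suppose first that $V$ is irreducible, and put $E_i = \Tor_i^{S(\mf{s})}(\Gr^FV, \mb{C})$. Lift $E_0$ to $V$, compatibly with $K$ and the filtration. The resulting map $P(E_0) \to V$ is surjective on associated gradeds, so it is a strict surjection. The associated graded of its kernel is the first syzygy module of $\Gr^FV$, which is minimally generated by $E_1$. Repeating the argument gives a strict resolution by the $P(E_i)$. It ends after at most $\dim\mf{s}$ steps by Hilbert's syzygy theorem, and the $E_i$ consist of $\lambda$-small $K$-types by Theorem \ref{thm:intro hc}. A general $V$ has finite length, and the result follows from the horseshoe lemma.
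\end{proof}

In particular, for any $(\mf{g}, K)$-module $V'$, the groups $\mathrm{Ext}^i_{\mf{g}, K}(V, V')$ are computed by a complex involving only the $\lambda$-small $K$-types of $V'$.

\subsection{Nilpotent orbits}

Let $\mb{O} \subset \mf{g}^*$ be a nilpotent $G$-orbit. Losev, Mason-Brown and Matvieievskyi \cite{LMBM} attach to it a maximal ideal $I(\mb{O}) \subset U(\mf{g})$, with real infinitesimal character $\lambda_\mb{O}$.

\begin{cor} \label{cor:orbits}
Every weight of the $G$-module $\Tor_\bullet^{S(\mf{g})}(\mb{C}[\mb{O}], \mb{C})$ lies in the Minkowski difference $\conv(W\lambda_\mb{O}) - \conv(W\lambda_\mb{O})$.
\end{cor}

\begin{proof}
The quotient $V = U(\mf{g})/I(\mb{O})$ is an irreducible $(\mf{g} \oplus \mf{g}, G)$-module with infinitesimal character $(\lambda_\mb{O}, -\lambda_\mb{O})$. By \cite[\S1.3]{DMB}, $\Gr^FV \cong \Gamma(\mb{O}, \mc{V})$ as $(S(\mf{g}), G)$-modules, for an irreducible equivariant vector bundle $\mc{V}$. As $V$ has a non-zero $G$-invariant vector, $\mc{V}$ is trivial. In this case $\mf{s} \cong \mf{k}$, so the bound in Lemma \ref{lem:small} is $m_{\lambda_\mb{O}}(x) + m_{-\lambda_\mb{O}}(x)$. Now apply Theorem \ref{thm:intro hc}.
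\end{proof}

This should be compared with Bezrukavnikov's filtration of the category of equivariant coherent sheaves on the nilpotent cone \cite{Be}, which leads to bounds in terms of the Lusztig--Vogan bijection.

\section{Cohomological induction and tempered representations} \label{sec:induction}

In this section we identify the $\lambda$-small $K$-types of a cohomologically induced module, and we deduce Theorems \ref{thm:intro bottom} and \ref{thm:intro tempered}.

\subsection{The bottom layer} \label{subsec:bottom}

Let $P \subset G$ be a $\theta$-stable parabolic subgroup with $\theta$-stable Levi factor $L$, and let $K_P$ and $K_L$ be their pre-images in $K$. Let $\mf{u}$ be the $L$-stable complement to $\Lie(P)$ in $\mf{g}$. Its roots are positive, and we write $\rho_P$ for half their sum. Let $V_L$ be an irreducible $(\mf{l}, K_L)$-module with real infinitesimal character $\lambda_L$, and assume that $\lambda = \lambda_L + \rho_P$ is dominant. The cohomologically induced module $V$ is then irreducible or zero. By \cite[Proposition 8.5]{DV}, there is an isomorphism of graded $K$-modules
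\begin{equation} \label{eq:induced}
\Gr^FV \cong \Ind_{K_P}^K Y,
\end{equation}
where $\Ind$ denotes algebraic induction, and $Y$ is a graded $K_P$-module whose restriction to $K_L$ is
\[ Y = S(\mf{u} \cap \mf{s}) \otimes \Gr^FV_L \otimes \det(\mf{u} \cap \mf{s}).\]

Choose a cocharacter $x$ of $K$ that is central in $L$ and has positive weights on $\mf{u}$. We may assume that $x \in \mf{t} \subset \mf{l}$. The lowest weight space of $x$ in $Y$ is $Y_0 = \Gr^FV_L \otimes \det(\mf{u} \cap \mf{s})$. The unipotent radical of $K_P$ lowers weights, so it acts trivially on $Y_0$. The \emph{bottom layer} of $\Gr^FV$ is the subspace $\Ind_{K_P}^KY_0$.

\begin{thm} \label{thm:bottom}
Let $E \subset \Gr^FV_L$ be the sum of all $\lambda_L$-small $K_L$-types. Then $\Gr^FV$ is generated over $S(\mf{s})$ by $\Ind_{K_P}^K(E \otimes \det(\mf{u} \cap \mf{s}))$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:intro hc}, it is enough to show that any $\lambda$-small $K$-type $\tau \subset \Gr^FV$ lies in this subspace. By \eqref{eq:induced}, the inclusion of $\tau$ corresponds to a $K_P$-equivariant map $\phi \colon \tau \to Y$. We must show that its image lies in $E \otimes \det(\mf{u} \cap \mf{s})$.

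Both $\lambda$ and $x$ are dominant, so $m_\lambda(x) = \lambda(x)$. Also $\rho_P(x) = \rho_\mf{s}(x) + \rho_\mf{k}(x)$. The weight of $x$ on $Y_0$ is therefore
\[ \lambda_L(x) + 2\rho_\mf{s}(x) = \lambda(x) + \rho_\mf{s}(x) - \rho_\mf{k}(x) = w_\lambda(x).\]
The weights of $x$ on $\tau$ are at most $w_\lambda(x)$, and those on $Y$ are at least $w_\lambda(x)$. So $\phi(\tau) \subset Y_0$, and each weight $\mu$ of $\phi(\tau)$ is a weight of $\tau$ with $\mu(x) = w_\lambda(x)$.

Now let $y \in \mf{t}_\mb{R}$ and let $\epsilon > 0$ be small. Then $x + \epsilon y$ is positive on $\mf{u}$, so it is made dominant by the Weyl group of $L$. Marking the functions attached to $L$ with a superscript, we find
\begin{align*}
m_\lambda(x + \epsilon y) &= m_\lambda(x) + \epsilon\big(m^L_{\lambda_L}(y) + \tfrac12\tr(y|\mf{u})\big),\\
\rho_\mf{s}(x + \epsilon y) &= \rho_\mf{s}(x) + \epsilon\big(\rho_{\mf{l} \cap \mf{s}}(y) + \tfrac12\tr(y|\mf{u} \cap \mf{s})\big),\\
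\rho_\mf{k}(x + \epsilon y) &= \rho_\mf{k}(x) + \epsilon\big(\rho_{\mf{l} \cap \mf{k}}(y) + \tfrac12\tr(y|\mf{u} \cap \mf{k})\big).
\end{align*}
The inequality $\mu(x + \epsilon y) \leq w_\lambda(x + \epsilon y)$ thus becomes
\[ \mu(y) - \tr(y|\mf{u} \cap \mf{s}) \leq w^L_{\lambda_L}(y).\]
By Lemma \ref{lem:small} for $L$, the $K_L$-types of $\phi(\tau) \otimes \det(\mf{u} \cap \mf{s})^{-1}$ are $\lambda_L$-small. This completes the proof.
\end{proof}

\subsection{Tempered representations}

We need the following description, in which the last item is taken from the proof of \cite[Proposition 9.5]{DV}.

\begin{prop}[{\cite[\S\S9.2--9.5]{DV}}] \label{prop:tempered}
An irreducible tempered module with real infinitesimal character is cohomologically induced, as in \S\ref{subsec:bottom}, from a module $V_L$ with the following properties.
\begin{enumerate}
\item The pair $(L, K_L)$ is split modulo its center, and $\lambda_L$ vanishes on all coroots of $L$.
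\item We have $V_L = \Gamma(Q, \gamma)$, where $\gamma$ is a twisted local system on the open $K_L$-orbit $Q$ in the flag variety $\mc{B}_L$. The lowest Hodge piece of the extension of $\gamma$ to $\mc{B}_L$ is a trivial bundle $\eta \otimes \mc{O}$, which restricts to $\gamma$ on $Q$. Here $\eta = F_0V_L$.
\item Let $z \in Q$ and let $\alpha$ be a simple root. There is a root homomorphism $\phi_\alpha \colon \mathrm{SL}_2 \to L$, relative to a $\theta$-stable maximal torus fixing $z$, that carries $g \mapsto (g^t)^{-1}$ to $\theta$. The orbit $C \cong \mb{P}^1$ of $z$ under $\phi_\alpha$ is the line of type $\alpha$ through $z$, and $C \cap Q \cong \mb{C}^\times$ is the open $\mathrm{SO}_2$-orbit. If $u$ is the coordinate on $\mb{C}^\times$, then $\gamma|_{C \cap Q}$ is a direct sum of twisted local systems $u^a\mc{O} \otimes \mc{O}(-1)$ with $0 < a < 1$.
\end{enumerate}
\end{prop}

\begin{lem} \label{lem:split}
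Every $\lambda_L$-small $K_L$-type in $V_L$ is contained in $F_0V_L$.
\end{lem}

\begin{proof}
To lighten the notation, assume that $L = G$. Fix $z$ and $\alpha$ as in Proposition \ref{prop:tempered}(3). Let $y \in \mf{k}$ be the image under $\phi_\alpha$ of an element of $\mf{so}_2$ with eigenvalues $\pm1$ on $\mb{C}^2$. It is conjugate under $K$ to an element of $\mf{t}_\mb{R}$.

We first claim that $w_\lambda(\pm y) = 1$. By Proposition \ref{prop:tempered}(1), $m_\lambda(\pm y) = 0$. As a module over $\phi_\alpha(\mf{sl}_2)$, the Lie algebra $\mf{g}$ is the sum of $\phi_\alpha(\mf{sl}_2)$, a trivial module, and the spans of the $\alpha$-strings through the roots $\beta \neq \pm\alpha$. The involution $\theta$ commutes with $y$ and exchanges the string through $\beta$ with the different string through $-\beta$. So the strings contribute equally to $\rho_\mf{s}(y)$ and $\rho_\mf{k}(y)$. On $\phi_\alpha(\mf{sl}_2)$, the weights of $y$ are $\pm2$ in $\mf{s}$ and $0$ in $\mf{k}$. This proves the claim. Consequently, the eigenvalues of $y$ on any $\lambda$-small $K$-type lie in $[-1, 1]$.

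By Theorem \ref{thm:intro hc}, this applies to $\eta$, because the lowest graded piece of $\Gr^FV$ consists of generators. Moreover, $y$ acts on $u$ with eigenvalue $\pm2$, and with odd eigenvalues on the sections of $\mc{O}(-1)$ over $C \cap Q$. By Proposition \ref{prop:tempered}(3), no eigenvalue of $y$ on $\Gamma(C \cap Q, \gamma)$ is an odd integer. So the eigenvalues of $y$ on $\eta$ lie in the \emph{open} interval $(-1, 1)$.

By Proposition \ref{prop:tempered}(2), the $K$-module $V$ is the space of regular functions $Q \to \eta$. Let $\tau \subset V$ be a $\lambda$-small $K$-type. Restriction to $C \cap Q$ is a $y$-equivariant map
\[ \tau \to \bigoplus_{m \in \mb{Z}} u^m \otimes \eta.\]
For $m \neq 0$, no eigenvalue of $y$ on $u^m \otimes \eta$ lies in $[-1, 1]$. Hence each $v \in \tau$ is constant on $C \cap Q$.

This holds for all $z$ and $\alpha$. So the pullback of $v$ to $G$ is a rational function that is right invariant under each minimal parabolic subgroup containing a fixed Borel subgroup. These subgroups, together with the Borel subgroup, generate $G$. Therefore $v$ is constant, that is, $v \in \eta$.
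\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro tempered}]
Write $V$ as in Proposition \ref{prop:tempered}. By Lemma \ref{lem:split}, the subspace $E$ in Theorem \ref{thm:bottom} is concentrated in one degree. So $\Gr^FV$ is generated in one degree, which must be its lowest degree $c$. The formula for $F_{c + p}V$ follows by induction on $p$.
\end{proof}

\section{Embedded components and unitarity} \label{sec:unitarity}

The last application rests on a simple observation: a module with small support needs a wide range of weights in its resolution. We make this precise in \S\ref{subsec:embedded}, deduce the unitarity criterion in \S\ref{subsec:unitarity}, and give an example in \S\ref{subsec:stein}.

\subsection{Embedded components} \label{subsec:embedded}

Put $R = \Gr^FV$, regarded as a $K$-equivariant coherent sheaf on $\mf{s}$. It is supported on the nilpotent elements, which form finitely many $K^0$-orbits \cite{KR}. So its associated subvarieties are closures of nilpotent $K^0$-orbits.

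\begin{proof}[Proof of Theorem \ref{thm:intro unitarity}(1)]
Suppose that $\overline{K^0e}$ is associated to $R$. Let $y$ be a cocharacter of $K$ centralizing a normal triple $(e, h, f)$. We show that \eqref{eq:excluded} fails.

Consider the transversal slice $\Sigma = e + \mf{s}^f$. The decomposition $\mf{s} = [\mf{k}, e] \oplus \mf{s}^f$ and the contracting $\mb{C}^\times$-action on $\Sigma$ show, as usual, that the action map $K^0 \times \Sigma \to \mf{s}$ is smooth and that $\Sigma \cap \overline{K^0e} = \{e\}$. Restriction to $\Sigma$ is therefore exact on $K^0$-equivariant sheaves. This has two consequences. First, the sections of $R$ supported on $\overline{K^0e}$ restrict to a non-zero, finite dimensional, $y$-stable submodule $T \subset R|_\Sigma$. Second, $R|_\Sigma$ has a $y$-equivariant resolution by the free modules
\[ \Tor_i^{S(\mf{s})}(R, \mb{C}) \otimes \mb{C}[\Sigma].\]
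By Theorem \ref{thm:intro hc}, the weights of $y$ on their generators lie in $[-w_\lambda(-y), w_\lambda(y)]$.

Write $\mb{C}[\Sigma] = S(D_+ \oplus D_0 \oplus D_-)$, splitting the linear coordinates centered at $e$ according to the sign of their weights. Let $d_\pm$ be the sum of the absolute values of the weights on $D_\pm$. Let $t_+ \geq t_-$ be the largest and smallest weights of $T$.

A vector in $T$ of weight $t_+$ is killed by $D_+$. It therefore gives a non-zero class of weight $t_+ + d_+$ in the top Koszul homology group of $R|_\Sigma$ over $S(D_+)$. This homology is also computed by the free resolution above, reduced modulo $D_+$. All weights in the reduced complex are at most $w_\lambda(y)$. Hence $t_+ + d_+ \leq w_\lambda(y)$. In the same way, $-t_- + d_- \leq w_\lambda(-y)$. Adding these inequalities gives
\begin{equation} \label{eq:width}
4\rho_{\mf{s}^f}(y) = d_+ + d_- \leq m_\lambda(y) + m_\lambda(-y) + 2\rho_\mf{s}(y) - 2\rho_\mf{k}(y).
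\end{equation}
As $y$-modules, $\mf{s} \cong \mf{k}/\mf{k}^e \oplus \mf{s}^f$, and $\mf{s}^f$ is dual to $\mf{s}^e$. So $\rho_\mf{s}(y) - \rho_\mf{k}(y) = \rho_{\mf{s}^e}(y) - \rho_{\mf{k}^e}(y)$, and \eqref{eq:width} becomes
\[ m_\lambda(y) + m_\lambda(-y) \geq 2\rho_{\mf{s}^e}(y) + 2\rho_{\mf{k}^e}(y) = 2\rho_{\mf{g}^e}(y). \qedhere\]
\end{proof}

\subsection{The unitarity criterion} \label{subsec:unitarity}

For Hermitian $V$, let $\varepsilon$ be the involution of $R$ that acts on $\Gr^F_pV$ by $(-1)^p\theta$. An element of $\mf{s}$ raises the degree by one and anticommutes with $\theta$. So $\varepsilon$ commutes with $S(\mf{s})$ as well as with $K$, and its eigenspaces give a decomposition $R = R^+ \oplus R^-$ of equivariant sheaves. By Theorem \ref{thm:criterion}, $V$ is unitary exactly when one summand is zero.

\begin{proof}[Proof of Theorem \ref{thm:intro unitarity}(2)]
The multiplicities of $R^+$ and $R^-$ along $\mb{O}$ add up to one. So one of the two summands is supported on $\overline{\mb{O}} - \mb{O}$. If it were non-zero, then a component of its support would be associated to $R$, contrary to part (1). Hence it is zero, and $V$ is unitary.
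\end{proof}

\begin{rmk}
The same proof works if multiplicity one is replaced by irreducibility of Vogan's isotropy representation at $\mb{O}$ \cite{Vo}. More generally, suppose that every point of the associated variety outside its open orbits is excluded by $\lambda$. Then a Hermitian $V$ is unitary if and only if $\varepsilon$ acts by a single scalar over the union of the open orbits.
\end{rmk}

\subsection{An example} \label{subsec:stein}

Regard $\mathrm{GL}_{2n}(\mb{C})$ as a real group, and let $\rho_n = (\frac{n - 1}{2}, \ldots, \frac{1 - n}{2})$. For $t \in \mb{R}$, let $V_t$ be the irreducible spherical module with infinitesimal character $(\rho_n + t, \rho_n - t)$ on each of the two factors of $\mf{g} = \mf{gl}_{2n} \oplus \mf{gl}_{2n}$. It is Hermitian. It is also a subquotient of a module induced from a character of $\mathrm{GL}_n \times \mathrm{GL}_n$, whose associated cycle is the closure of the orbit with Jordan type $(2^n)$, with multiplicity one.

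The boundary orbits have Jordan types $(2^k, 1^{2n - 2k})$ with $k < n$. For $e$ in such an orbit, let $y$ scale one Jordan block of size one and fix the other $2n - k - 1$ blocks. Then
\[ 2\rho_{\mf{g}^e}(y) = 2(2n - k - 1) \geq 2n, \qquad m_\lambda(y) + m_\lambda(-y) = 2(n - 1 + 2|t|).\]
So for $|t| < \frac12$, every boundary point is excluded. Part (1) of Theorem \ref{thm:intro unitarity} then shows that $V_t$ has the same associated cycle as the induced module, and part (2) shows that $V_t$ is unitary. This is the whole of Stein's complementary series \cite{St}.

\end{document}
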